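\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\CP{\mathbb{C}\mathrm{P}}
\def\co{\colon\thinspace}

\numberwithin{equation}{section}

\begin{document}

\title{A note on the Bogomolov--Miyaoka--Yau line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Yau proved that a compact complex surface with $c_1^2=3c_2>0$ is either $\CP^2$ or a quotient of the ball. We show that this fails for symplectic $4$-manifolds, answering a question of Stern: each point of the line $c_1^2=3c_2>0$ is realized by infinitely many symplectic manifolds that are not complex surfaces. They are obtained by gluing the boundary of a cusped ball quotient to itself, much as Kawauchi did with the trace of an amphichiral knot. We also show that Kawauchi's own gluing is symplectic for the figure-eight knot, so that $\Sigma(2,3,7)$ bounds a Liouville rational homology ball.
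\end{abstract}

\maketitle

\section{Introduction} \label{sec: intro}

Let $X$ be a closed, connected, symplectic $4$-manifold. Its Chern numbers are determined by its Euler characteristic and signature:
\[
c_2(X)=\chi(X), \qquad c_1^2(X)=2\chi(X)+3\sigma(X).
\]
We say that $X$ lies on the \emph{Bogomolov--Miyaoka--Yau line}, or \emph{BMY line}, if $c_1^2(X)=3c_2(X)>0$. Equivalently, $\chi(X)=3n$ and $\sigma(X)=n$ for some integer $n\ge1$, and then $c_1^2(X)=9n$.

By a \emph{ball quotient} we mean the quotient of the unit ball in $\C^2$ by a torsion-free lattice in $\mathrm{PU}(2,1)$. Miyaoka \cite{Miyaoka} and Yau \cite{Yau} proved that every surface of general type satisfies $c_1^2\le 3c_2$. The case of equality is rigid: a compact complex surface with $c_1^2=3c_2>0$ is either $\CP^2$ or a ball quotient \cite{Yau, MiyaokaEquality}. In particular, there are only finitely many such surfaces for each $n$.

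It is a long-standing problem to decide how much of this survives for symplectic manifolds. The inequality is open, once blow-ups of ruled surfaces are excluded. As for rigidity, Stern \cite{Stern} asked whether the line contains a symplectic manifold, with any fundamental group, that is not one of these complex surfaces. To our knowledge, no such manifold has been found. In Section \ref{sec: main}, we will prove:

\begin{theorem} \label{thm: main}
For all integers $n\ge1$ and $g\ge0$, there is a closed, aspherical, symplectic $4$-manifold $X_{n,g}$ with
\[
c_1^2(X_{n,g})=3c_2(X_{n,g})=9n \qquad\text{and}\qquad b_1(X_{n,g})=9n+2g,
\]
whose fundamental group contains $\Z^2$. It is not homotopy equivalent to $\CP^2$ or to a ball quotient, and no complex structure induces its orientation.
\end{theorem}

Thus, every point of the BMY line is realized by infinitely many homotopy types of symplectic manifolds. Being aspherical, these manifolds are minimal.

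The construction has an analogue in knot concordance. Kawauchi \cite{Kawauchi} showed that every strongly negative amphichiral knot is slice in a rational homology ball. In Levine's account \cite{Levine}, one takes the $0$-trace of the knot and glues its boundary to itself by a free, orientation-reversing involution. Closing up a boundary in this way costs no Euler characteristic. For the figure-eight knot, the boundary is a torus bundle over the circle, and the gluing amounts to attaching a torus bundle over the M\"obius band.

We would like to close up the cusps of a noncompact ball quotient at no cost in Euler characteristic, since that should keep us on the BMY line. A cusp cross-section is again a torus bundle, but it is a Nil manifold, so it has no orientation-reversing diffeomorphism at all. Our gluing can be described piecewise. We cut the boundary along tori into copies of $T^2\times I$, and we glue these to one another in pairs. This amounts to attaching a torus bundle over a surface with many boundary components. It turns out that the result is symplectic as soon as the fiber is homologically nontrivial (Proposition \ref{prop: gluing}), and this is easily arranged.

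In Kawauchi's gluing the fiber is trivial in real homology, so that argument does not apply. Nevertheless, for the figure-eight knot the gluing is symplectic for a different reason, now with Lagrangian fibers. In Section \ref{sec: ball}, we deduce:

\begin{theorem} \label{thm: ball}
For every $k\ge1$, the result of $1/k$ surgery on the figure-eight knot bounds a Liouville domain that is a rational homology ball with fundamental group $\Z_2$. In particular, the Brieskorn sphere $\Sigma(2,3,7)$ bounds such a domain.
\end{theorem}

\begin{remark}
Fintushel and Stern \cite{FS} showed that $\Sigma(2,3,7)$ bounds a smooth rational homology ball. Symplectic rational homology ball fillings have been ruled out for many contact Brieskorn spheres by Etnyre, Ozbagci, and Tosun \cite{EOT} and by Alfieri, Cavallo, and Matkovi\v{c} \cite{ACM}, but $\Sigma(2,3,7)$ is among the cases that they leave open. This manifold has only one tight contact structure up to contactomorphism \cite{MarkTosun}, so the one that we fill is the Milnor fillable structure. No such filling can be Stein. Indeed, it would then be an integer homology ball, whereas $\Sigma(2,3,7)$ has nonzero Rokhlin invariant.
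\end{remark}

Before giving the proofs, we place Theorem \ref{thm: main} among earlier work and record what we have borrowed.

\begin{itemize}
\item
Stipsicz \cite{Stipsicz} constructed simply connected symplectic manifolds close to the BMY line. Roulleau and Urz\'ua \cite{RU} constructed simply connected complex surfaces with $c_1^2/c_2$ arbitrarily close to $3$. All of these lie strictly below the line.

\item
LeBrun \cite{LeBrun} showed that rigidity does hold, with $\CP^2$ set aside, for manifolds on the line that have a nonzero Seiberg--Witten invariant and an Einstein metric. The manifolds $X_{n,g}$ have nonzero Seiberg--Witten invariants by Taubes \cite{Taubes}, so his metric hypothesis cannot be dropped.

\item
The cusped ball quotient that we use is due to Hirzebruch \cite{Hirzebruch}. In the smooth category, closing up boundary components with torus bundles is a known way to build aspherical $4$-manifolds; see Edmonds \cite{Edmonds}, and Capovilla \cite{Capovilla} for cusped ball quotients. What is needed here is a symplectic structure on the result.

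\item
Proposition \ref{prop: gluing} combines Thurston's construction of symplectic forms on surface bundles \cite{Thurston} with Gompf's perturbation of essential Lagrangian tori to symplectic ones \cite{Gompf}. It is closely related to the weak fillability of contact torus bundles \cite{Giroux, DingGeiges}. The symplectic form in Theorem \ref{thm: ball} is a quotient of one found by Mitsumatsu \cite{Mitsumatsu} and Geiges \cite{Geiges}.
\end{itemize}

Our examples have large fundamental groups, and our method does not seem able to avoid this. In particular, we do not answer the following:

\begin{question}
Is there a symplectic $4$-manifold on the BMY line with $b_1=0$ that is not diffeomorphic to a complex surface? Is there a simply connected one?
\end{question}

Nor do we settle the inequality itself. However, the construction shows that it would fail if the next question had a positive answer (see Remark \ref{rem: log}).

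\begin{question} \label{q: log}
Is there a closed symplectic $4$-manifold $M$ with $b_1(M)=0$ that contains $k\ge1$ disjoint symplectic tori of self-intersection $-1$, where $k>3c_2(M)-c_1^2(M)$?
\end{question}

\section{Proof of Theorem \ref{thm: main}} \label{sec: main}

Throughout this section, homology and cohomology have real coefficients unless otherwise stated.

We begin with Hirzebruch's surface. Let $\zeta=e^{\pi i/3}$ and $E=\C/\Z[\zeta]$. In $E\times E$, with coordinates $(z,w)$, consider the four elliptic curves
\[
\{w=0\},\qquad \{z=0\},\qquad \{w=z\},\qquad \{w=\zeta z\}.
\]
Each has self-intersection $0$. Since $\zeta$ and $1-\zeta$ are units in $\Z[\zeta]$, any two of them meet only at the origin, and they meet transversely there. Let $M$ be the blow-up of $E\times E$ at the origin, with any K\"ahler form $\omega_M$. The proper transforms $T_1,\dots,T_4$ of the four curves are disjoint symplectic tori of self-intersection $-1$. Hirzebruch \cite{Hirzebruch} showed that $M-\bigcup T_i$ is a ball quotient, with one cusp for each $T_i$; see also \cite{DiCerboStover}.

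Identify $H_1(M;\Z)$ with $\Z[\zeta]^2$. Let $a_i\subset T_i$ be simple closed curves in the classes
\[
[a_1]=(1,0),\qquad [a_2]=(0,1),\qquad [a_3]=(\zeta,\zeta),\qquad [a_4]=(1,\zeta).
\]
These classes form a basis of $H_1(M;\Z)$.

By the symplectic neighborhood theorem, a neighborhood of $T_i$ can be identified with a disk bundle over $T_i$, with projection $\pi_i$ and radial coordinate $r$, in such a way that
\[
\omega_M=\pi_i^*(\omega_M|_{T_i})+d\bigl(\tfrac12r^2\alpha_i\bigr).
\]
Here $\alpha_i$ is a connection form on the unit circle bundle. Because the Euler number is nonzero, we may take $d\alpha_i$ to be a nonzero constant multiple of $\pi_i^*(\omega_M|_{T_i})$. Away from $T_i$, we then have
\begin{equation} \label{eq: model}
\omega_M=d\bigl(h_i(r)\,\alpha_i\bigr)
\end{equation}
for some function $h_i$. Let $\nu_1,\dots,\nu_4$ be disjoint, smaller, closed disk bundles $\{r\le r_0\}$, and let $P=M-\bigcup\operatorname{int}\nu_i$.

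Fiber $T_i$ over the circle, with $a_i$ as one of the fibers. Composing this fibration with $\pi_i$ makes $\partial\nu_i$ a torus bundle over the circle. Its fibers are the tori $\pi_i^{-1}(a)\cap\partial\nu_i$, where $a$ runs over the curves parallel to $a_i$. Note that $d\alpha_i$ vanishes on each of these tori, since it is pulled back from $T_i$ and the torus projects to a curve. Choose a curve $c_i$ in one of these tori that projects homeomorphically to $a_i$.

\begin{lemma} \label{lemma: P}
The manifold $P$ has the following properties.
\begin{enumerate}
\item $\chi(P)=1$ and $\sigma(P)=3$.
\item The classes $[c_1],\dots,[c_4]$ form a basis of $H_1(P)$.
\item With its boundary orientation, each component of $\partial P$ is a torus bundle whose monodromy is a single right-handed Dehn twist.
\item $P$ is aspherical, and each component of $\partial P$ is $\pi_1$-injective.
\end{enumerate}
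\end{lemma}

\begin{proof}
We have $\chi(M)=1$ and $\sigma(M)=-1$, while $\chi(\nu_i)=0$ and $\sigma(\nu_i)=-1$. Additivity gives (1).

The kernel of the surjection $H_1(P)\to H_1(M)$ is spanned by the meridians of the $T_i$. Each meridian is already null-homologous in $\partial\nu_i$, because the Euler number is $-1$. This gives (2).

For (3), the monodromy is a power of the Dehn twist along the meridian, and the exponent is the Euler number up to sign. To find the sign, recall that $T^3$ is surgery on the Borromean rings with coefficients $(0,0,0)$. The mapping torus of a right-handed Dehn twist is obtained from it by $-1$ surgery on a meridian of one component. Blowing down gives coefficients $(+1,0,0)$, which describe the boundary of the disk bundle over $T^2$ with Euler number $+1$ (see \cite{GompfStipsicz}). The circle bundles with Euler numbers $+1$ and $-1$ are not orientation-preservingly diffeomorphic. Since $\partial P=\bigsqcup-\partial\nu_i$ consists of bundles with Euler number $+1$, the twist is right-handed.

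Finally, $P$ is a compact core of a complete, finite-volume, complex hyperbolic manifold, and its boundary components are cusp cross-sections. This gives (4).
\end{proof}

We now describe the self-gluing. Fix $n\ge1$ and $g\ge0$. Let $S$ be the fiber sum of the elliptic surface $E(n)$ with $T^2\times\Sigma_g$. Thus $S$ is a genus-one Lefschetz fibration over $\Sigma_g$ with $12n$ nodal fibers. It has a section, its monodromy group is $\mathrm{SL}_2(\Z)$, and $\sigma(S)=-8n$. Remove from $\Sigma_g$ a small open disk around each critical value, leaving a surface $B$. Let $f\co W\to B$ be the restriction of $S$ to $B$. This is a torus bundle, whose fiber we denote by $F$.

The neighborhood of a nodal fiber has signature $0$, so
\begin{equation} \label{eq: W}
\chi(W)=0\qquad\text{and}\qquad\sigma(W)=-8n.
\end{equation}
The group $\mathrm{SL}_2(\Z)$ has no coinvariants in $H_1(F)$. Hence $H_1(F)\to H_1(W)$ is zero, and $f_*\co H_1(W)\to H_1(B)$ is an isomorphism.

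Let $Q$ be the disjoint union of $3n$ copies of $P$. It has $12n$ boundary components. Relabel the copies of the curves $c_i$ as $c_1,\dots,c_{12n}$, so that there is one in each component. By Lemma \ref{lemma: P}(3), each component of $\partial Q$ is isomorphic, as an oriented torus bundle, to the boundary of the neighborhood of a nodal fiber. We may therefore choose an orientation-reversing diffeomorphism $\partial Q\to\partial W$ that takes fibers to fibers. Define
\[
X=X_{n,g}=Q\cup_\partial W.
\]
This is a closed, connected, oriented $4$-manifold.

\begin{remark}
The surface $B$ is the mapping cylinder of a map from $\partial B$ to a graph, which is two-to-one over the interior of each edge. Correspondingly, $X$ is the quotient of $Q$ obtained by cutting $\partial Q$ into copies of $T^2\times I$, two for each edge, and identifying them in pairs. This is the piecewise gluing mentioned in the introduction.
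\end{remark}

\begin{lemma} \label{lemma: algtop}
We have $\chi(X)=3n$, $\sigma(X)=n$, and $b_1(X)=9n+2g$. Moreover, $X$ is aspherical, and $\pi_1(F)\cong\Z^2$ injects into $\pi_1(X)$.
\end{lemma}

\begin{proof}
By Lemma \ref{lemma: P}(1) and \eqref{eq: W}, we have $\chi(X)=3n$ and $\sigma(X)=3\cdot3n-8n=n$.

Consider the Mayer--Vietoris sequence
\[
H_1(\partial W)\to H_1(Q)\oplus H_1(W)\to H_1(X)\to H_0(\partial W)\to H_0(Q)\oplus H_0(W).
\]
Since $X$ is connected, the kernel of the last map has dimension $12n-(3n+1)+1=9n$. The classes $[c_j]$ span $H_1(Q)$, and they vanish in $H_1(W)$ because each $c_j$ lies in a fiber. The cokernel of the first map is therefore the quotient of $H_1(W)\cong H_1(B)$ by the image of $H_1(\partial B)$. This quotient is $H_1(\Sigma_g)$, so $b_1(X)=9n+2g$.

The surface $B$ is aspherical and has $\pi_1$-injective boundary components, so the same is true of $W$, and $\pi_1(F)$ injects into $\pi_1(W)$. By Lemma \ref{lemma: P}(4), $X$ is thus a union of aspherical pieces along aspherical, $\pi_1$-injective boundary components. Such a union is aspherical, and the fundamental group of each piece injects.
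\end{proof}

The next lemma is the reason for our choice of the curves $a_i$.

\begin{lemma} \label{lemma: fiber}
The class $[F]$ is nonzero in $H_2(X)$.
\end{lemma}

\begin{proof}
A section of $f$ gives a class $s\in H_2(W,\partial W)$ with $s\cdot[F]=1$. By Lemma \ref{lemma: P}(2), the image of $\partial s$ in $H_1(Q)$ equals $\sum t_j[c_j]$ for some real numbers $t_j$.

Since $[c_j]$ vanishes in $H_1(W)$, there is a class $u_j\in H_2(W,\partial W)$ with $\partial u_j=[c_j]$. We may push $F$ into a component of $\partial W$. Up to sign, $u_j\cdot[F]$ is then the intersection number of $\partial u_j$ with $F$ in that component. This number is zero, because $c_j$ is disjoint from a generic fiber.

The class $s-\sum t_ju_j$ therefore has intersection number $1$ with $F$, and its boundary is null-homologous in $Q$. Capping it off in $Q$ produces a class in $H_2(X)$ whose intersection number with $F$ is $1$.
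\end{proof}

It remains to find a symplectic form. We state the criterion in general.

\begin{proposition} \label{prop: gluing}
Let $X=Q\cup_\partial W$ be a closed, oriented $4$-manifold. Suppose that $f\co W\to B$ is a bundle with closed, oriented surface fiber $F$ over a compact, connected, oriented surface, and that the orientation of $W$ is that of fiber times base. Assume that:
\begin{enumerate}
\item there is a closed $2$-form $\omega$ on $X$ such that $\omega\wedge\omega>0$ on $Q$ and $\omega$ restricts to zero on every fiber of $f$; and
\item $[F]\ne0$ in $H_2(X)$.
\end{enumerate}
Then $X$ has a symplectic form that induces its orientation and is positive on every fiber of $f$.
\end{proposition}

\begin{proof}
By (2), there is a closed $2$-form $\eta_0$ on $X$ with $\int_F\eta_0=1$. We first modify it, following Thurston \cite{Thurston}. Cover $B$ by finitely many contractible open sets $U_k$ over which $f$ is trivial. Let $\eta_k$ be the pullback to $f^{-1}(U_k)\cong F\times U_k$ of a positive area form on $F$ with total area $1$. Then $\eta_k-\eta_0=d\lambda_k$ on $f^{-1}(U_k)$ for some $1$-form $\lambda_k$. Let $\{\rho_k\}$ be a partition of unity subordinate to the cover. Extend the $1$-form $\sum(\rho_k\circ f)\lambda_k$ from $W$ to a $1$-form $\lambda$ on $X$, and set $\eta=\eta_0+d\lambda$. On any fiber, $\eta$ restricts to a convex combination of the $\eta_k$, so it is positive there.

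Since $Q$ is compact, we may fix $\epsilon>0$ such that $(\omega+\epsilon\eta)^2>0$ on $Q$. This inequality then holds on an open set $U\supset Q$. The image $f(X-U)$ is a compact subset of the interior of $B$. Choose a nonnegative $2$-form $\tau$ on $B$ that is positive on this subset and vanishes near $\partial B$. Extended by zero, $f^*\tau$ is a closed form on $X$. For $C>0$, consider the closed form
\[
\Omega=\omega+\epsilon\eta+C\,f^*\tau .
\]
The wedge product of any $2$-form with $f^*\tau$ depends only on the restriction of that $2$-form to the fibers. Hence $\omega\wedge f^*\tau=0$ and $f^*\tau\wedge f^*\tau=0$, and so
\[
\Omega^2=(\omega+\epsilon\eta)^2+2C\epsilon\,\eta\wedge f^*\tau .
\]
The form $\eta\wedge f^*\tau$ is nonnegative everywhere and is positive on the compact set $X-U$. Thus $\Omega^2>0$ on $U$ for every $C$, and $\Omega^2>0$ on $X-U$ once $C$ is large. Finally, $\Omega$ restricts to $\epsilon\eta$ on each fiber.
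\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
We verify the hypotheses of Proposition \ref{prop: gluing} for $X=X_{n,g}$. The second one is Lemma \ref{lemma: fiber}. For the first, let $\omega$ equal $\omega_M$ on each copy of $P$. Near a boundary component, this form is given by \eqref{eq: model} for $r\ge r_0$. Identify a collar of the adjacent component of $\partial W$ with $\partial\nu_i\times(r_0-\delta,r_0]$, in such a way that the fibers of $f$ in the collar are the tori of $\partial\nu_i$ at each level $r$. Extend $\omega$ over this collar as $d(\tilde h_i(r)\alpha_i)$, where $\tilde h_i$ equals $h_i$ near $r_0$ and vanishes near $r_0-\delta$. Extend it by zero over the rest of $W$.

The form $\omega$ is closed, and it is symplectic on $Q$. On a fiber in the collar, $r$ is constant and $d\alpha_i$ vanishes, so
\[
\omega=\tilde h_i'(r)\,dr\wedge\alpha_i+\tilde h_i(r)\,d\alpha_i
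\]
restricts to zero. It is identically zero along the remaining fibers. Hence $X$ is symplectic.

By Lemma \ref{lemma: algtop}, we have $c_2(X)=3n$ and $c_1^2(X)=6n+3n=9n$. The same lemma computes $b_1(X)$ and shows that $X$ is aspherical with $\Z^2\subset\pi_1(X)$. A compact ball quotient is negatively curved, so its fundamental group does not contain $\Z^2$, by Preissmann's theorem. A noncompact one has $H_4=0$, and $\CP^2$ is simply connected. Thus $X$ is homotopy equivalent to none of these. A complex structure inducing the orientation of $X$ would have $c_1^2=3c_2>0$, and so it would make $X$ either $\CP^2$ or a ball quotient.
\end{proof}

\begin{remark} \label{rem: log}
Let $M$ be any closed symplectic $4$-manifold with $b_1(M)=0$ that contains $k\ge1$ disjoint symplectic tori of self-intersection $-1$. Let $Q$ consist of twelve copies of the exterior of these tori, with any choice of the curves $a_i$, and take $n=k$ in the definition of $W$. Since $H_1(Q)=0$, the proof of Lemma \ref{lemma: fiber} still applies, and so does the construction of $\omega$. We obtain a symplectic manifold $X$ with $\chi(X)=12\chi(M)>0$ and $\sigma(X)=12\sigma(M)+4k$. Therefore
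\[
c_1^2(X)-3c_2(X)=12\bigl(c_1^2(M)-3c_2(M)+k\bigr).
\]
A positive answer to Question \ref{q: log} would thus give a symplectic manifold with $c_1^2>3c_2>0$.
\end{remark}

\section{Proof of Theorem \ref{thm: ball}} \label{sec: ball}

Let $\varphi$ be the golden ratio, and let
\[
A=\begin{pmatrix}1&1\\1&0\end{pmatrix},\qquad\text{so that}\qquad A^2=\begin{pmatrix}2&1\\1&1\end{pmatrix}=A+I.
\]
Choose linear coordinates $(u,v)$ on $\R^2$ in which $A(u,v)=(\varphi u,-\varphi^{-1}v)$. On $T^2\times(0,\infty)\times\R$, with coordinates $(q,r,p)$, consider the Liouville form $\lambda=r\,du+p\,dv$. It is preserved by the map
\[
G(q,r,p)=(Aq,\ \varphi^{-1}r,\ -\varphi p),
\]
which generates a free and proper $\Z$-action. The Liouville vector field $r\partial_r+p\partial_p$ points out of the invariant region $\{|rp|\le1\}$. Hence
\[
N=\{|rp|\le1\}/\langle G\rangle
\]
is a compact Liouville domain. It is a bundle over the M\"obius band with Lagrangian torus fibers, and its double cover is the domain of \cite{Mitsumatsu, Geiges}.

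Since $G$ exchanges the hypersurfaces $rp=1$ and $rp=-1$, the boundary of $N$ is $Y=\{rp=1\}/\langle G^2\rangle$, the mapping torus of $A^2$. The curve $\gamma=\{q=0\}\subset Y$ is Legendrian. Its exterior is the punctured torus bundle with monodromy $A^2$, which is the exterior of the figure-eight knot $K$. Thus $Y=S^3_0(K)$, and $\gamma$ is the core of the surgery solid torus.

Using $(q,r)$ as coordinates on $Y$, define $\iota(q,r)=(Aq,\varphi^{-1}r)$. This is a free, orientation-reversing involution of $Y$ that preserves $\gamma$. The manifold $N$ is the mapping cylinder of $Y\to Y/\iota$, so it is exactly the piece that Kawauchi attaches.

\begin{lemma} \label{lemma: framing}
The contact framing of $\gamma$ is the slope of the meridian of $K$.
\end{lemma}

\begin{proof}
The vector field $\partial_v$ is transverse to the contact planes, and $G^2$ preserves its direction. It therefore determines the contact framing. The involution $\iota$ takes this direction to its opposite, which determines the same slope on the boundary of the exterior of $\gamma$. So the framing slope is preserved by $\iota$.

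Any orientation-reversing diffeomorphism of the exterior of $K$ preserves the longitude, and it also preserves the meridian \cite{GordonLuecke}. It therefore takes each slope $s$ to $-s$, and it preserves no other slopes. The longitude of $K$ is the meridian of $\gamma$, so it is not a framing of $\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: ball}]
Stabilize $\gamma$ a total of $k-1$ times, and attach a Weinstein $2$-handle to $N$ along the result. This gives a Liouville domain $R_k$. By Lemma \ref{lemma: framing}, $\partial R_k$ has a surgery diagram consisting of $K$ with coefficient $0$ and a meridian of $K$ with coefficient $-k$. A slam dunk identifies $\partial R_k$ with $S^3_{1/k}(K)$. For $k=1$, this is $\Sigma(2,3,7)$.

We have $\pi_1(N)=\Z^2\rtimes_A\langle t\rangle$, where $\gamma$ represents $t^2$. Setting $t^2=1$ kills the image of $A^2-I=A$, which is all of $\Z^2$. Hence $\pi_1(R_k)\cong\Z_2$, and $b_1(R_k)=0$. Since $\partial R_k$ is connected, duality gives $b_3(R_k)=0$. Finally, $\chi(R_k)=\chi(N)+1=1$, so $b_2(R_k)=0$ as well.
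\end{proof}

\end{document}
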